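\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vy}{\bm{y}}
\newcommand{\vz}{\bm{z}}
\newcommand{\vb}{\bm{b}}
\newcommand{\vp}{\bm{p}}
\newcommand{\vq}{\bm{q}}
\newcommand{\vr}{\bm{r}}
\newcommand{\vv}{\bm{v}}
\newcommand{\vg}{\bm{\gamma}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\aff}{\mathrm{GL}^{\mathrm{aff}}_n(\F)}
\newcommand{\ROF}{\mathrm{ROF}}
\newcommand{\VPe}{\mathrm{VP}_{\mathrm{e}}}
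\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}

\title{Polynomial-Size Hitting and Interpolating Sets\\ for Orbits of Read-Once Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The orbits of read-once formulas under invertible affine maps form a dense subclass of $\VPe$. Medini and Shpilka constructed a hitting set of size $n^{O(\log n)}$ for this class. We bring the size down to a polynomial, and extend the result to larger classes. Our results are as follows:
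\begin{enumerate}
\item Over every field, the orbits of $n$-variate read-once formulas have an explicit hitting set, and even an explicit interpolating set, of size $n^{O(1)}$.
\item Over every field, there is an explicit polynomial-size hitting set for the orbits of polynomials of constant individual degree and constant \emph{tree rank}. These include the multilinear read-once oblivious algebraic branching programs of constant width. If the characteristic is zero or larger than the individual degree, then that degree may be polynomially large.
\item In characteristic zero, there is an explicit polynomial-size hitting set for sums of a constant number of polynomials from the orbits in item~1, each with \emph{its own} affine map. The same holds for constant tree rank and individual degree, and with any polynomial of polynomially bounded degree in place of the sum.
\end{enumerate}
All three results come from one bivariate generator of polynomial degree. It carries out the $\log n$ rounds of a halving argument with a single seed, and each round multiplies its degree by only a constant.
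\end{abstract}

\tableofcontents

\section{Introduction}

No explicit hitting set of subexponential size is known for $\VPe$, the class of polynomials with polynomial-size formulas. Medini and Shpilka \cite{MS21} proposed to approach this problem through \emph{dense} subclasses, that is, subclasses whose closure contains $\VPe$. A natural example is obtained from a read-once formula by substituting linearly independent linear functions for its variables. Every formula is a limit of such polynomials, since a small perturbation makes its leaves independent.

For this class, \cite{MS21} gave a hitting set of size $n^{O(\log n)}$. The logarithm comes from a recursion. A suitable derivative of a read-once formula is a product of formulas of at most half the size, and each derivative is paid for with fresh seed variables. In the absence of a change of basis, Minahan and Volkovich \cite{MV18} showed how to avoid this cost. Their argument relies on different subformulas reading different coordinates, which is no longer true in an orbit, and \cite{MS21} remark that they were unable to adapt it. This leaves the following question.

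\begin{problem}\label{prob:main}
Do the orbits of read-once formulas have explicit hitting sets and interpolating sets of polynomial size?
\end{problem}

We answer both parts positively, over every field. For the hitting set we use only two properties of a read-once formula: it is multilinear, and its coefficient matrix has small rank across every edge of a tree. The result therefore covers several other dense orbits as well.

\subsection{Basic definitions}

\subsubsection{Circuit classes}

A \emph{read-once formula} (ROF) is a binary tree whose leaves compute polynomials $\alpha y_i+\beta$, with distinct variables at distinct leaves. An internal node whose children compute $\Phi_1,\Phi_2$ computes $\Phi_1+\Phi_2+\alpha$ or $\Phi_1\Phi_2+\alpha$. The constants are arbitrary elements of $\F$. As they may be zero, we can assume that each of $y_1,\ldots,y_n$ labels a leaf.

For $g\in\F[y_1,\ldots,y_n]$ and $S\subseteq[n]$, view $g$ as a polynomial in the variables outside $S$, and let $V_S(g)\subseteq\F[\vy_S]$ be the span of its coefficients. Put $\rk_S(g)=\dim V_S(g)$. This is the least $r$ such that $g=\sum_{a=1}^r u_a(\vy_S)v_a(\vy_{[n]\setminus S})$.

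\begin{definition}
A polynomial $g$ has \emph{tree rank} at most $w$ if there is a rooted binary tree with leaf set $[n]$ such that $\rk_{S_u}(g)\le w$ for every node $u$, where $S_u$ is the set of leaves below $u$. We denote by $\cN(w,d)$ the class of polynomials of tree rank at most $w$ and individual degree at most $d$.
\end{definition}

These are the polynomials computed by tree tensor networks of bond dimension $w$ (cf.\ \cite{HK09}). An ROF $\Phi$ belongs to $\cN(2,1)$, because for each gate $u$ we have $\Phi=a\Phi_u+b$ with $a,b$ free of $\vy_{S_u}$. A \emph{read-once oblivious algebraic branching program} (ROABP) of width $w$ computes an entry of a product $M_1(y_{\pi(1)})\cdots M_n(y_{\pi(n)})$ of $w\times w$ matrices, for a permutation $\pi$. Such an entry has tree rank at most $w^2$, and so does the trace of the product. In particular, the continuant polynomial of \cite{MS21} lies in $\cN(4,1)$.

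\subsubsection{Orbits, hitting sets and interpolating sets}

The \emph{orbit} of a class $\cC$ of $n$-variate polynomials is
\[
\cC^{\aff}=\{g(A\vx+\vb)\mid g\in\cC,\ A\in\mathrm{GL}_n(\F),\ \vb\in\F^n\}.
\]
A set of points is a \emph{hitting set} for a class if no nonzero member of the class vanishes on all of it. It is an \emph{interpolating set} if no two distinct members agree on all of it. A polynomial map $\cG$ is a \emph{generator} for the class if $f\circ\cG\ne0$ for every nonzero member $f$.

Suppose that $\cG$ has $k$ variables and the members of the class have degree at most $\delta$. Then $\cG(W^k)$ is a hitting set for any set $W$ of $\delta\cdot\deg\cG+1$ field elements. All our sets are obtained in this way. They are \emph{explicit}, meaning that they are computable from $W$ in polynomial time. As in \cite{MS21}, if $\F$ is too small then $W$ is taken from an extension field of polynomial size. This is unavoidable: each point of $\F_2^n$ is the only point of $\F_2^n$ at which some ROF $\prod_i(x_i+a_i)$ is nonzero.

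\subsubsection{$k$-independent maps}

A polynomial map into $\F^n$ is \emph{$1$-independent} if it has a variable $z$ such that, for every $i$, some assignment to the other variables turns the map into $z$ times the $i$th unit vector. A \emph{$k$-independent map} is a sum of $k$ such maps on disjoint variables \cite{MS21}. It can be specialized to parametrize any coordinate subspace of dimension at most $k$. The generator of Shpilka and Volkovich \cite{SV15} is an explicit example, with $2k$ variables and degree $n$, whenever $|\F|\ge n$. When we add two maps, their variables are always disjoint.

\subsection{Our results}

For integers $n\ge1$ and $C\ge2$ we construct a map $\Gamma_{n,C}\in\Z[t,\tau]^n$ of degree at most $(2n)^{O(C\log C)}$ (Definition~\ref{def:gen}). For fixed $C$ it is computable in time polynomial in $n$. It has integer coefficients, so it is defined over every field.

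\subsubsection{Orbits of read-once formulas}

\begin{theorem}\label{thm:rof}
There is an absolute constant $C$ such that the following hold over every field $\F$.
\begin{enumerate}
\item If $0\ne f\in\ROF^{\aff}$, then $f\circ\Gamma_{n,C}\neq0$.
\item If $f_1,f_2\in\ROF^{\aff}$ are distinct and $\cG$ is a $2$-independent map, then $(f_1-f_2)\circ(\Gamma_{n,C}+\cG)\ne0$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Over every field, $\ROF^{\aff}$ has an explicit hitting set and an explicit interpolating set of size $n^{O(1)}$.
\end{corollary}

\subsubsection{Orbits of polynomials of bounded tree rank}

Our main technical result contains the first part of Theorem~\ref{thm:rof}.

\begin{theorem}\label{thm:tree}
For all $w,d\ge1$ there is a computable constant $C_0(w,d)$ such that, for every $C\ge C_0(w,d)$, every $n$ and every field $\F$, the map $\Gamma_{n,C}$ is a generator for $\cN(w,d)^{\aff}$. Hence this class has an explicit hitting set of size $n^{O_{w,d}(1)}$.
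\end{theorem}

If the characteristic is zero or large, the exponent need not depend on $d$.

\begin{theorem}\label{thm:deg}
If the characteristic of $\F$ is zero or larger than $d$, then $\cN(w,d)^{\aff}$ has an explicit hitting set of size $d^4\cdot n^{O_w(1)}$. The same bound therefore holds for the orbits of width-$w$ ROABPs of individual degree $d$.
\end{theorem}

\subsubsection{Sums of orbits}

The polynomials in the next theorem may come with unrelated trees and unrelated affine maps.

\begin{theorem}\label{thm:sum}
For all $k,w,d$ there is a constant $C$ with the following property. Let $\F$ have characteristic zero, let $f_1,\ldots,f_k\in\cN(w,d)^{\aff}$, and let $\cG$ be a $C$-independent map. Then $f\circ(\Gamma_{n,C}+\cG)\ne0$ for every nonzero $f\in\F[f_1,\ldots,f_k]$.
\end{theorem}

\begin{corollary}
In characteristic zero, the polynomials $f$ as above that have degree at most $\delta$ have an explicit hitting set of size $(n\delta)^{O_{k,w,d}(1)}$. In particular, sums of $k$ members of $\ROF^{\aff}$ have explicit hitting and interpolating sets of size $n^{O_k(1)}$.
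\end{corollary}

Theorem~\ref{thm:sum} is proved by a compactness argument, which gives no bound on $C$. Thus the corollary provides a polynomial-time construction for each fixed $k,w,d$, but does not bound its exponent.

\subsection{Polynomial Identity Testing}

\paragraph{Read-once formulas:}
Shpilka and Volkovich \cite{SV15} gave quasipolynomial-size hitting sets for sums of constantly many ROFs, and Minahan and Volkovich \cite{MV18} reduced the size to a polynomial. For orbits, \cite{MS21} obtained the $n^{O(\log n)}$ hitting set mentioned above. They also obtained an interpolating set of that size for formulas in alternating normal form. Saha and Thankey \cite{ST21} gave quasipolynomial-size hitting sets for the orbits of several bounded-occur models. More recently, Kaplan, Shpilka and Tal \cite{KST26} gave a hitting set of size $(n+1)^{2(\log n+6s)}$ for the orbit of a sum of $2s$ ROFs, where one affine map is applied to the whole sum. We know of no earlier bound of the form $n^{o(\log n)}$ for $\ROF^{\aff}$.

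\paragraph{Algebraic branching programs:}
Gurjar, Korwar and Saxena \cite{GKS17} constructed polynomial-size hitting sets for constant-width ROABPs with a known variable order, in zero or large characteristic. For orbits of multilinear ROABPs of width $w$, \cite{ST21} achieved size $(nw)^{O(w^6\log n)}$. Bhargava and Ghosh \cite{BG22} achieved size $(ndw)^{O(w^2\log n\cdot\min\{w^2,d\log w\})}$ for individual degree $d$, in characteristic zero or larger than $d$. For constant $w$, Theorems~\ref{thm:tree} and~\ref{thm:deg} make both of these bounds polynomial. Our dependence on $w$ is worse than theirs.

\subsection{More related work}

Bhardwaj et al.\ \cite{BLM26} recently constructed polynomial-size hitting sets, in characteristic zero, for polynomials whose partial derivatives span a space of polynomial dimension. That class is closed under affine maps, but it does not contain the ROF $y_1\cdots y_n$. Like them, we bound an order of vanishing along a curve, although the curve and the analysis are different.

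We use several known tools. The rank condenser is that of Gabizon and Raz \cite{GR08}, and the splitting of trees is in the style of Brent \cite{Bre74}. Lemma~\ref{lem:pivot} is a multivariate form of the classical criterion for the orders of a Wronskian (see \cite{SV86}), and is close to the cone-closed bases of \cite{FGS18}. Maps that preserve algebraic independence were introduced to identity testing in \cite{BMS13,ASSS16}. The case analysis in Section~\ref{sec:rof} follows the pattern of \cite{GKST17} and \cite{MS21}: either two polynomials share their structure, or a low-order witness separates them. Section~\ref{sec:sum} adapts the classical proof that a differential field is linearly disjoint from new constants (see \cite{Kol73}), and uses ultraproducts to obtain uniform bounds, as in \cite{DS84}.

\subsection{Proof technique}

Our generator has the form
\[
\Gamma(t,\tau)=\sum_{j=1}^{O(\log n)}t^{B^j}\vg_j(\tau),\qquad \deg\vg_j\le H_j=n^{O(1)}\cdot B^{2j},
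\]
for a large constant $B$. Think of $t$ as infinitesimal. The $j$th term is then a small step in direction $\vg_j$, whose task is to handle the parts of the tree that have about $2^j$ leaves.

Let $\theta$ be a polynomial associated with such a part. Expand $\theta$ around the point reached after $j-1$ steps, at the scale of the next step, and let $Q$ be the coefficient of the lowest power of $t$. If $Q(\vg_j)\ne0$, then $\theta\circ\Gamma\ne0$, whatever the later steps are. The difficulty is that $Q$ already depends on $\tau$. We overcome it using two observations.

\begin{enumerate}
\item The lowest power of $t$ has exponent $O(B^j)$. Since the $\tau$-degrees of the steps grow faster than their $t$-degrees, the $\tau$-degree of $Q$ is only $O(H_j/B)$.
\item $Q$ has constant degree and depends on a constant number of linear forms. More generally, for every $i$ it depends on $2^{O(i)}$ linear forms that were already determined $i$ steps earlier. These forms have $\tau$-degree $O(H_j/B^{2i})$.
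\end{enumerate}

A single rank condenser from $n$ dimensions to constantly many would multiply the degree by $n$ at every step, giving $n^{O(\log n)}$ again. The second observation allows us to condense gradually, from $n$ to $\sqrt n$ dimensions and so on. The expensive condensers then only need to preserve old linear forms, whose degrees are very small. This yields one vector $\vg_j$ of degree at most $H_j$ that works for every such $Q$.

\subsection{Discussion}

We have not optimized the exponents, and they are large. We do not show that our sets are \emph{robust} in the sense of \cite{MS21}, so we obtain no hitting set for $\VPe$ itself. We also do not treat the orbits of general sparse polynomials, whose tree rank is unbounded. The following questions remain.

\begin{problem}
Does Theorem~\ref{thm:sum} hold in positive characteristic? Can the size in Theorem~\ref{thm:tree} be made polynomial in $w$ as well as in $n$?
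\end{problem}

\subsection{Organization}
Section~\ref{sec:prelim} collects facts on trees, Wronskians and linear forms. Section~\ref{sec:gen} constructs the generator. Theorems~\ref{thm:tree} and~\ref{thm:deg} are proved in Section~\ref{sec:tree}, Theorem~\ref{thm:rof} in Section~\ref{sec:rof}, and Theorem~\ref{thm:sum} in Section~\ref{sec:sum}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

For a multi-index $\alpha$ we write $|\alpha|=\sum_i\alpha_i$. The Hasse derivatives $\partial^\alpha$ are defined by $g(\vy+\vz)=\sum_\alpha(\partial^\alpha g)(\vy)\vz^\alpha$. They satisfy
\[
\partial^\alpha(gh)=\sum_{\beta\le\alpha}\partial^\beta g\cdot\partial^{\alpha-\beta}h
\qquad\text{and}\qquad
\partial^{\eta}\partial^\beta=\binom{\beta+\eta}{\beta}\partial^{\beta+\eta}.
\]
We write $\partial_i$ for $\partial/\partial y_i$. The coefficient of $t^e$ in $h$ is $[t^e]h$, and $\ord h$ is the least $e$ for which it is nonzero, with $\ord 0=\infty$.

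Let $\Omega=\bigcup_{r\ge1}\overline{\F}[\tau^{1/r}]$, and let $\K$ be its fraction field. The \emph{height} $\hgt$ of an element of $\Omega$ is its largest exponent of $\tau$, with $\hgt0=0$. The height of a polynomial or a matrix over $\Omega$ is the largest height of a coefficient or an entry. We allow fractional exponents so that, in characteristic $p$, an element of height $h$ has a $p$th root, of height $h/p$.

\subsection{Pieces of a tree}

Fix $0\ne g\in\cN(w,d)$ and a tree that witnesses its tree rank, and write $V_S=V_S(g)$. For disjoint $S,S'$ we have
\begin{equation}\label{eq:tensor}
V_{S\cup S'}\subseteq(V_S\otimes\F[\vy_{S'}])\cap(\F[\vy_S]\otimes V_{S'})=V_S\otimes V_{S'}.
\end{equation}
A \emph{piece} is a nonempty set of the form $S_u$, or of the form $S_u\setminus S_v$ with $v$ a descendant of $u$. A set and its complement have the same rank, so \eqref{eq:tensor} gives $\dim V_S\le w^2$ for every piece $S$.

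\begin{lemma}\label{lem:split}
Let $S$ be a piece. If $i\in S$, then $S\setminus\{i\}$ is a disjoint union of at most three pieces. If $|S|\ge2$, then $S$ is a disjoint union of at most five pieces of size at most $|S|/2$.
\end{lemma}

\begin{proof}
Write $S=X_1\cup\cdots\cup X_r$, where the $X_a$ are the leaf sets of the subtrees hanging off the path from $u$ to $v$, in order. If $S=S_u$, take $r=1$. Any union of consecutive $X_a$ is a piece. For the first claim, let $X_a$ contain $i$, and take $\bigcup_{b<a}X_b$, $\bigcup_{b>a}X_b$ and $X_a\setminus\{i\}$, omitting empty sets.

For the second claim, let $a$ be minimal with $|X_1\cup\cdots\cup X_a|>|S|/2$. Then $\bigcup_{b<a}X_b$ and $\bigcup_{b>a}X_b$ have size at most $|S|/2$. If $|X_a|>|S|/2$, take a lowest node $u'$ with $S_{u'}\subseteq X_a$ and $|S_{u'}|>|S|/2$. Split $X_a$ into $X_a\setminus S_{u'}$ and the leaf sets of the two children of $u'$.
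\end{proof}

For a piece $S$, let $\cA_S$ be the algebra $\F[V_S]$ if $|S|\ge2$, and $\F[y_i]$ if $S=\{i\}$. In both cases $\trdeg\cA_S\le w^2$.

\begin{definition}
A polynomial $\theta\in\F[\vy]$ has \emph{type $(m,j)$} if it lies in the algebra generated by the $\cA_S$, as $S$ ranges over at most $m$ pairwise disjoint pieces of size at most $2^j$.
\end{definition}

Lemma~\ref{lem:split} and \eqref{eq:tensor} give the following.

\begin{observation}\label{obs:type}
A polynomial of type $(m,j)$ also has type $(5^im,j-i)$, for every $0\le i\le j$.
\end{observation}

\subsection{Wronskians}

Let $\vr$ be a vector of polynomials in $\F[\vy]$, and let $S\subseteq[n]$. Order the multi-indices supported in $S$ by the graded lexicographic order $\prec$. Call $\alpha$ a \emph{pivot} of $\vr$ if $\partial^\alpha\vr$ is not in the $\F(\vy)$-span of $\{\partial^\beta\vr:\beta\prec\alpha\}$. If $\vr$ consists of $u$ linearly independent polynomials in $\vy_S$, then there are exactly $u$ pivots, because the entries of $\vr(\vy+\vz)$ are linearly independent over $\F(\vy)$.

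\begin{lemma}\label{lem:pivot}
Let $\alpha_1\prec\alpha_2\prec\cdots$ be the pivots. Then $2^{|\supp\alpha_a|}\le a$. If the characteristic is zero or larger than the individual degrees of $\vr$, then also $|\alpha_a|\le a-1$.
\end{lemma}

\begin{proof}
Let $\beta\le\alpha$ coordinatewise, with $\binom\alpha\beta\ne0$ in $\F$. We show that if $\beta$ is not a pivot, then neither is $\alpha$. Write $c\,\partial^\beta\vr=\sum_{\eta\prec\beta}c_\eta\partial^\eta\vr$, with polynomial coefficients and $c\ne0$, and apply $\partial^{\alpha-\beta}$. The left side contains the term $c\binom\alpha\beta\partial^\alpha\vr$. Every other term, on either side, is a multiple of some $\partial^{\alpha'}\vr$ with $\alpha'\prec\alpha$. So $\alpha$ is not a pivot.

Hence there are at most $a$ such $\beta$ for $\alpha=\alpha_a$. Every $\beta$ obtained by zeroing some coordinates of $\alpha$ has $\binom\alpha\beta=1$, which gives the first claim. Under the assumption on the characteristic, every $\beta\le\alpha$ qualifies, which gives the second.
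\end{proof}

\subsection{Polynomials in few linear forms}

\begin{observation}\label{obs:few}
Let $\ell_1,\ldots,\ell_k\in\K[\vz]$ be linear forms. The elements of $\K[\ell_1,\ldots,\ell_k]$ that have individual degree at most $D$ in $\vz$ have total degree at most $kD$, and they span a space of dimension at most $(D+1)^k$.
\end{observation}

\begin{proof}
We may assume that the forms are independent. Choose $k$ coordinates on which they remain independent. Setting the other coordinates to zero is injective and degree-preserving on $\K[\ell_1,\ldots,\ell_k]$.
\end{proof}

The next lemma takes the place of the Jacobian criterion, which fails in small characteristic.

\begin{lemma}\label{lem:forms}
Let $\cL\subseteq\K[\vz]$ be a vector space that is closed under Hasse derivatives. Suppose that $\cL$ is spanned by homogeneous polynomials over $\Omega$ of height at most $h$, and let $k=\trdeg_\K\K[\cL]$. Then $\cL\subseteq\K[\ell_1,\ldots,\ell_k]$ for some linear forms $\ell_i$ over $\Omega$ of height at most $2^kh$.
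\end{lemma}

\begin{proof}
Suppose that independent forms $\ell_1,\ldots,\ell_i$ have been chosen, starting from $i=0$. Let $Z_i$ be their common kernel over $\overline\K$, and let $\eta_i$ be the sum of their heights. If all the spanning polynomials of positive degree vanish on $Z_i$, we stop. Otherwise let $Q=Q_{i+1}$ be one of least positive degree $q$ that does not.

For $0<|\alpha|<q$, the polynomial $\partial^\alpha Q$ is a combination of spanning polynomials of degree $q-|\alpha|$, so it vanishes on $Z_i$. Therefore $Q(\vz+\vv)=Q(\vz)+Q(\vv)$ for all $\vz,\vv\in Z_i$. As $Q$ is homogeneous, $q$ is $1$ or a power of the characteristic.

By Cramer's rule, $Z_i$ has a basis $\{\vv_s\}_{s\in J}$ over $\Omega$ of height at most $\eta_i$, indexed by a set $J$ of coordinates, such that $c\vz=\sum_{s\in J}z_s\vv_s$ on $Z_i$ for some $0\neq c\in\Omega$. Put
\[
\ell_{i+1}=\sum_{s\in J}Q(\vv_s)^{1/q}z_s .
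\]
Then $c^qQ=\ell_{i+1}^q$ on $Z_i$. In particular, $\ell_{i+1}$ is independent of the earlier forms. Its height is at most $h+\eta_i$, so $\eta_i\le(2^i-1)h$ for all $i$.

Say that the process stops after $k'$ steps. For a spanning polynomial $Q$ and $\vv\in Z_{k'}$ we have $Q(\vz+\vv)=\sum_\alpha(\partial^\alpha Q)(\vv)\vz^\alpha=Q(\vz)$, since only the terms with $|\alpha|=\deg Q$ survive. Hence $\cL\subseteq\K[\ell_1,\ldots,\ell_{k'}]$. The polynomials $Q_1,\ldots,Q_{k'}$ are homogeneous in these $k'$ forms, and their only common zero is $\ell_1=\cdots=\ell_{k'}=0$. By the theorem on the dimension of fibers, they are algebraically independent. Thus $k'=k$.
\end{proof}

\section{The generator and its properties}\label{sec:gen}

Fix $n\ge1$ and $C\ge2$, and put
\[
L=\lceil\log_2n\rceil+1,\qquad R=(C+1)^{C+12},\qquad B=CR.
\]

\begin{definition}
A polynomial $Q\in\Omega[x_1,\ldots,x_n]$ is \emph{$H$-simple} if
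\begin{enumerate}
\item $\deg Q\le C$ and $\hgt Q\le H/R$, and
\item for every $i\ge1$, it is a polynomial over $\K$ in at most $C^i$ linear forms over $\Omega$, each of height at most $H/R^i$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:dir}
Let $H$ be a positive multiple of $R^{2L}$. There is a vector $\vg\in\Z[\tau]^n$ of degree at most $H$ such that, over every field, $Q(\vg)\ne0$ for every nonzero $H$-simple $Q$. For fixed $C$, it is computable in time polynomial in $n$ and $H$.
\end{lemma}

\begin{proof}
We use two simple facts. First, a nonzero polynomial in $\Omega[Y]$ of height less than $e$ remains nonzero at $Y=\tau^e$. Second, if $X$ is a $k\times N$ matrix of rank $k$ over $\K$, then
\begin{equation}\label{eq:GR}
\det\bigl(X\cdot(Y^{ab})_{a\in[N],\,b\in[k]}\bigr)\ne0
\end{equation}
\cite{GR08}. To see this, apply row operations so that the last nonzero entries of the rows lie in columns $a_1<\cdots<a_k$. Entry $(r,b)$ of the product then has degree $a_rb$, and the identity permutation gives the unique term of largest degree in the determinant.

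Let $n_s=C^{2^s}$, and let $s_*\ge0$ be minimal with $n_{s_*}\ge n$. Then $2^{s_*}\le2L$. We regard $Q$ as a polynomial in $n_{s_*}$ variables. For $0\le s<s_*$ define
\[
e_s=3n_sH/R^{2^s},\qquad M_s=(\tau^{e_sab})_{a\in[n_{s+1}],\,b\in[n_s]},\qquad P_s=P_{s+1}M_s,
\]
where $P_{s_*}$ is the identity matrix. We show by downward induction on $s$ that
\begin{equation}\label{eq:inv}
Q(P_s\vx)\ne0\qquad\text{and}\qquad\hgt P_s\le H\cdot(C^6/R)^{2^s}.
\end{equation}

This is clear for $s=s_*$. Assume it for $s+1$. As $R\ge C^{12}$, we have $\hgt P_{s+1}\le H/R^{2^s}$. By the definition of simplicity with $i=2^s$, the nonzero polynomial $Q(P_{s+1}\vx)$ is a polynomial in $k\le n_s$ linear forms of height at most $2H/R^{2^s}$. After discarding some of them we may assume that they are independent. Let $X$ be their coefficient matrix. The polynomial in \eqref{eq:GR} has height less than $e_s$, so $XM_s$ has rank $k$. The forms thus stay independent after the substitution $M_s$, and $Q(P_s\vx)\neq0$. Moreover,
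\[
\hgt P_s\le H/R^{2^s}+e_sn_sn_{s+1}=(1+3n_s^4)H/R^{2^s}\le n_s^6H/R^{2^s}.
\]
This proves \eqref{eq:inv}.

Now $Q(P_0\vx)$ is a nonzero polynomial in $C$ variables, of degree at most $C$. Its height is at most $(1+C^7)H/R$, which is less than $e=C^8H/R$. It therefore stays nonzero under the Kronecker substitution $x_a=Y^{(C+1)^{a-1}}$ followed by $Y=\tau^e$. Let $\vg$ consist of the first $n$ coordinates of $P_0\vx$ after these substitutions. It depends neither on $Q$ nor on the field, and its degree is at most $\bigl(C^6+C^8(C+1)^{C-1}\bigr)H/R\le H$. The bound on the running time is immediate.
\end{proof}

\begin{definition}\label{def:gen}
For $j\ge0$ put $T_j=B^j$ and $H_j=B^{2L+2j}$. Let $\vg_j$ be the vector of Lemma~\ref{lem:dir} for $H=H_j$. Define
\[
\Gamma_{n,C}(t,\tau)=\sum_{j=1}^Lt^{T_j}\vg_j(\tau).
\]
\end{definition}

The degree of this map is at most $2B^{4L}=(2n)^{O(C\log C)}$.

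\section{Orbits of polynomials of bounded tree rank}\label{sec:tree}

We first prove Theorem~\ref{thm:tree}. Fix $0\ne g\in\cN(w,d)$ with its tree, an invertible matrix $A$ and a vector $\vb$. Choose $N\ge1$ such that
\begin{equation}\label{eq:N}
\binom{N+k}{k}>(Nd+1)^{k-1}\qquad\text{for }1\le k\le w^2.
\end{equation}
This is possible because the left side has degree $k$ in $N$. Set
\[
u_0=\binom{N+w^2}{w^2},\quad D=u_0Nd,\quad m=5+3u_0^2,\quad\kappa=w^2m,\quad C_1=10D\kappa,\quad C_0=2^{w^2}C_1.
\]
These constants depend only on $w$ and $d$. Let $C\ge C_0$, and put
\[
\vp_j=\vb+A\sum_{i=1}^jt^{T_i}\vg_i\qquad\text{and}\qquad\vp=\vp_L .
\]
Our goal is to show that $g(\vp)\ne0$.

Every monomial $t^a\tau^b$ that occurs in $\vp_j$ satisfies $b\le aB^{2L+j}$. This inequality is preserved under products, which gives the following.

\begin{observation}\label{obs:height}
Let $\theta\in\F[\vy]$ and $\lambda,e\ge0$. Then $[t^e]\,\theta(\vp_j+t^\lambda\vz)$ has height at most $eB^{2L+j}$. If $e<T_{j+1}$, the same bound holds for $[t^e]\,\theta(\vp)=[t^e]\,\theta(\vp_j)$.
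\end{observation}

\subsection{Initial forms}

For $0\ne\theta\in\K[t][\vy]$ and an integer $\lambda\ge0$, write
\[
\theta(\vp+t^\lambda\vz)=t^{\nu_\lambda(\theta)}\bigl(\ini_\lambda\theta+O(t)\bigr),\qquad0\ne\ini_\lambda\theta\in\K[\vz].
\]
We call $\ini_\lambda\theta$ the \emph{initial form} of $\theta$ at scale $\lambda$. It need not be homogeneous. Its degree in $z_i$ is at most the degree of $\theta$ in $y_i$. Since $\nu_\lambda(\theta)=\min_\alpha\bigl(\ord(\partial^\alpha\theta)(\vp)+\lambda|\alpha|\bigr)$, we have
\begin{equation}\label{eq:slope}
\nu_{\lambda'}(\theta)\le\nu_\lambda(\theta)+(\lambda'-\lambda)\deg\ini_\lambda\theta\qquad\text{for }\lambda'\ge\lambda.
\end{equation}

\begin{observation}\label{obs:indep}
If $\ini_\lambda\theta_1,\ldots,\ini_\lambda\theta_r$ are algebraically independent over $\K$, then $\theta_1,\ldots,\theta_r$ are algebraically independent over $\K(t)$. The same holds for linear independence.
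\end{observation}

\begin{proof}
Take a relation among the $t^{-\nu_\lambda(\theta_a)}\theta_a$ whose coefficients lie in $\K[t]$ and are not all divisible by $t$. Substitute $\vy=\vp+t^\lambda\vz$, and then set $t=0$.
\end{proof}

Our induction maintains the following property. The point is that the linear forms in it do not change as the scale becomes finer.

\begin{definition}
Let $S$ be a piece and $k=\trdeg\cA_S$. We say that $S$ is \emph{$j$-flat} if there are linear forms $\ell_1,\ldots,\ell_k\in\Omega[\vz_S]$, of height at most $CH_j$, with the following property. For every $\lambda\ge T_{j+1}$, the $\K[t]$-span of $\cA_S$ contains $k$ elements whose initial forms at scale $\lambda$ are algebraically independent and lie in $\K[\ell_1,\ldots,\ell_k]$.
\end{definition}

A singleton $\{i\}$ is $j$-flat for every $j$, because $\ini_\lambda(y_i-p_i)=z_i$, where $p_i$ is the $i$th coordinate of $\vp$.

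\begin{lemma}\label{lem:flatuse}
Suppose that every piece of size at most $2^j$ is $j$-flat. Let $\theta\ne0$ have type $(m',j)$, and let $\lambda\ge T_{j+1}$. Then $\ini_\lambda\theta$ is a polynomial in at most $w^2m'$ linear forms of height at most $CH_j$.
\end{lemma}

\begin{proof}
Consider the pieces that witness the type of $\theta$, and let $k\le w^2m'$ be the sum of their transcendence degrees. Flatness provides $k$ linear forms $\ell_1,\ldots,\ell_k$ and $k$ elements $\theta_1,\ldots,\theta_k$. The pieces are disjoint, so the initial forms of all the $\theta_a$ together are algebraically independent. On the other hand, $\theta,\theta_1,\ldots,\theta_k$ lie in an algebra of transcendence degree at most $k$ over $\K(t)$. By Observation~\ref{obs:indep}, $\ini_\lambda\theta$ is algebraic over $\K(\ell_1,\ldots,\ell_k)$. A polynomial that is algebraic over this field belongs to $\K[\ell_1,\ldots,\ell_k]$.
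\end{proof}

\subsection{Hitting polynomials in flat pieces}

\begin{lemma}\label{lem:hit}
Let $1\le j\le L$. Suppose that, for every $0\le i<j$, every piece of size at most $2^i$ is $i$-flat. If $0\ne\theta\in\F[\vy]$ has type $(m,j-1)$ and individual degree at most $D$, then $\ord\theta(\vp)\le C_1T_j$.
\end{lemma}

\begin{proof}
\textbf{Step 1: bounding $\nu=\nu_{T_j}(\theta)$.}
For $1\le i\le j$, the polynomial $\theta$ has type $(5^{j-i}m,i-1)$. Lemma~\ref{lem:flatuse} and Observation~\ref{obs:few} give
\begin{equation}\label{eq:degs}
\deg\ini_{T_i}\theta\le D\kappa5^{j-i}.
\end{equation}
At scale $0$ we have $\nu_0(\theta)=0$ and $\ini_0\theta=\theta(\vb+\vz)$. This polynomial has degree at most $D\kappa5^j$, because $\theta$ involves at most $m2^{j-1}$ variables. Applying \eqref{eq:slope} along the scales $0,T_1,\ldots,T_j$, and using $B\ge10$, we get
\[
\nu\le\sum_{i=0}^{j-1}T_{i+1}D\kappa5^{j-i}\le5D\kappa T_j\sum_{r\ge0}(5/B)^r\le C_1T_j .
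\]

\textbf{Step 2: the initial form does not vanish at $\vz=0$.}
We have $\vp=\vp_{j-1}+t^{T_j}(A\vg_j+O(t))$. Translating $\vz$ by a vector over $\K[t]$ does not change the order in $t$. Therefore
\[
\theta(\vp_{j-1}+t^{T_j}\vz)=t^\nu\bigl(Q(\vz)+O(t)\bigr),\qquad\text{where }Q(\vz+A\vg_j)=\ini_{T_j}\theta,
\]
and $[t^\nu]\,\theta(\vp)=Q(A\vg_j)$.

We claim that $Q$ is $H_j$-simple. By \eqref{eq:degs} its degree is at most $D\kappa\le C$. By Observation~\ref{obs:height},
\[
\hgt Q\le C_1T_jB^{2L+j-1}=C_1H_j/B\le H_j/R .
\]
For $1\le i\le j$, the polynomial $\theta$ has type $(5^{i-1}m,j-i)$. By Lemma~\ref{lem:flatuse}, $\ini_{T_j}\theta$ is a polynomial in at most $\kappa5^{i-1}\le C^i$ linear forms of height at most $CH_{j-i}\le H_j/R^i$. Its translate $Q$ is a polynomial in the same forms. For $i>j$ we use the at most $m2^{j-1}\le C^i$ variables that occur in $Q$, which have height $0$. This proves the claim.

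The matrix $A$ is invertible and has entries in $\F$, so $Q(A\vx)$ is also nonzero and $H_j$-simple. Lemma~\ref{lem:dir} gives $Q(A\vg_j)\ne0$. Hence $\ord\theta(\vp)=\nu\le C_1T_j$.
\end{proof}

\subsection{A certificate for flatness}

Let $S$ be a piece with $|S|\ge2$. Choose a transcendence basis $h_1,\ldots,h_k\in V_S$ of $\cA_S$. Let $\vr$ be the vector of all monomials of degree at most $N$ in $h_1,\ldots,h_k$. It has $u=\binom{N+k}k\le u_0$ entries. They are linearly independent and have individual degree at most $Nd$. For a tuple $\bm\beta=(\beta_1,\ldots,\beta_u)$ of multi-indices supported in $S$, put
\[
W_{\bm\beta}=\det(\partial^{\beta_1}\vr,\ldots,\partial^{\beta_u}\vr)\in\F[\vy_S],
\]
and call $\sum_a|\beta_a|$ the \emph{weight} of $\bm\beta$. Let $W_S\ne0$ be this determinant for the tuple of pivots of $\vr$, and let $\delta$ be the weight of that tuple. The pivots are chosen greedily in a graded order, so $W_{\bm\beta}=0$ whenever $\bm\beta$ has weight less than $\delta$.

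\begin{lemma}\label{lem:wtype}
If $2\le|S|\le2^j$, then $W_S$ has type $(m,j-1)$ and individual degree at most $D$.
\end{lemma}

\begin{proof}
The degree bound is clear. By Lemma~\ref{lem:pivot}, the pivots involve at most $u_0^2$ variables in total. Using Lemma~\ref{lem:split}, split $S$ into at most five pieces of size at most $2^{j-1}$, and then split off each of these variables as a singleton. This leaves at most $5+3u_0^2=m$ pieces. The algebra generated by their algebras contains the entries of $\vr$, by \eqref{eq:tensor}. It is closed under Hasse derivatives in the variables that were split off, so it contains $W_S$.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $1\le j\le L$. If $\ord W_S(\vp)\le C_1T_j$, then $S$ is $j$-flat.
\end{lemma}

\begin{proof}
Among the tuples of weight $\delta$, choose $\bm\beta$ that minimizes $\mu=\ord W_{\bm\beta}(\vp)$. Then $\mu\le C_1T_j<T_{j+1}$. Let $\bm\beta[a,\alpha]$ be $\bm\beta$ with $\beta_a$ replaced by $\alpha$. For $a\in[u]$ define
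\[
Q_a(\vz_S)=\sum_{|\alpha|=|\beta_a|}\bigl([t^\mu]\,W_{\bm\beta[a,\alpha]}(\vp)\bigr)\vz^\alpha .
\]
These polynomials are homogeneous, and by Observation~\ref{obs:height} they have height at most $C_1H_j$. They are linearly independent, since $\vz^{\beta_b}$ occurs in $Q_a$ exactly when $b=a$. Let $\cL$ be their $\K$-span. Now fix any $\lambda\ge T_{j+1}$, and note that $\cL$ does not depend on $\lambda$.

\textbf{Step 1: $\cL$ is a space of initial forms.}
Let $U$ be the $\K[t]$-span of the entries of $\vr$. Define $\theta_a\in U$ by replacing the $a$th vector in the determinant $W_{\bm\beta}(\vp)$ with $\vr(\vy)$. Taylor expansion gives
\[
\theta_a(\vp+t^\lambda\vz)=\sum_\alpha t^{\lambda|\alpha|}\,W_{\bm\beta[a,\alpha]}(\vp)\,\vz^\alpha .
\]
The terms with $|\alpha|<|\beta_a|$ vanish, as their tuples have weight less than $\delta$. The terms with $|\alpha|=|\beta_a|$ have order at least $\lambda|\beta_a|+\mu$, by the choice of $\bm\beta$. The remaining terms have larger order, because $\lambda>\mu$. Hence $\ini_\lambda\theta_a=Q_a$. By Observation~\ref{obs:indep}, the initial forms of elements of $U$ span a space of dimension at most $u$. That space is therefore $\cL$.

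\textbf{Step 2: $\cL$ is closed under Hasse derivatives.}
Let $\vv\in\K^n$ and $\vp'=\vp+t^\lambda\vv$. Since $\vp'\equiv\vp\pmod{t^{\mu+1}}$, the computation in Step~1 applies to $\vp'$ with the same $\bm\beta$, $\mu$ and $Q_a$. It yields $\theta'_a\in U$ with
\[
\theta'_a\bigl(\vp+t^\lambda(\vv+\vz)\bigr)=t^{\lambda|\beta_a|+\mu}\bigl(Q_a(\vz)+O(t)\bigr).
\]
Thus $Q_a(\vz-\vv)=\ini_\lambda\theta'_a\in\cL$. So $\cL$ is closed under translations. As $\K$ is infinite, interpolation in $\vv$ shows that it is closed under Hasse derivatives.

\textbf{Step 3: counting dimensions.}
Let $k'=\trdeg\K[\cL]$. The $\theta_a$ lie in the $\K[t]$-span of $\cA_S$, so Observation~\ref{obs:indep} gives $k'\le k$. By Lemma~\ref{lem:forms}, $\cL\subseteq\K[\ell_1,\ldots,\ell_{k'}]$ for linear forms in $\vz_S$ of height at most $2^{w^2}C_1H_j\le CH_j$. The elements of $\cL$ have individual degree at most $Nd$, so Observation~\ref{obs:few} gives
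\[
\binom{N+k}{k}=\dim\cL\le(Nd+1)^{k'}.
\]
By \eqref{eq:N}, $k'=k$. Hence some $k$ of the initial forms $Q_a=\ini_\lambda\theta_a$ are algebraically independent. The forms $\ell_i$ were obtained from $\cL$ alone, so they do not depend on $\lambda$, and $S$ is $j$-flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We show by induction on $0\le j<L$ that every piece $S$ of size at most $2^j$ is $j$-flat. This holds for singletons, which settles $j=0$. If $|S|\ge2$, then Lemma~\ref{lem:wtype}, the induction hypothesis and Lemma~\ref{lem:hit} give $\ord W_S(\vp)\le C_1T_j$. By Lemma~\ref{lem:flat}, $S$ is $j$-flat.

Finally, $g\in\cA_{[n]}$ and $n\le2^{L-1}$, so $g$ has type $(m,L-1)$. Its individual degree is at most $d\le D$. By Lemma~\ref{lem:hit}, $g(\vp)=g(A\Gamma_{n,C}+\vb)$ has finite order, so it is nonzero.
\end{proof}

\subsection{Large individual degree}

\begin{proof}[Proof of Theorem~\ref{thm:deg}]
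Let $\sigma$ and $s$ be new variables, and put $\bm\sigma=(\sigma,\sigma^2,\ldots,\sigma^n)$. We show that $\bm\sigma+s\Gamma_{n,C}$ is a generator, for $C=C_0(w,w)$. This suffices, since the map has four variables and the polynomials in the class have degree at most $nd$.

Let $0\ne f=g(A\vx+\vb)$ with $g\in\cN(w,d)$, and let $\vq=A\bm\sigma+\vb$. Each $q_i$ is a nonconstant polynomial in $\sigma$. Write
\[
g(\vq+s\vz)=s^e\bigl(g^\circ(\vz)+O(s)\bigr),\qquad 0\ne g^\circ\in\F(\sigma)[\vz].
\]
Translating and scaling the variables preserves every $\rk_S$, and setting $s=0$ cannot increase it. So $g^\circ$ has tree rank at most $w$.

We claim that its individual degree is less than $w$. Fix $i$, and let $r=\dim V_{\{i\}}(g)\le w$. By Lemma~\ref{lem:pivot}, the pivots of a basis of $V_{\{i\}}(g)$ are $0,\ldots,r-1$. The corresponding Wronskian is a nonzero element of $\F[y_i]$, so it does not vanish at $q_i$. After a change of basis over $\F(\sigma)$ we may therefore write
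\[
g(\vq+\vz)=\sum_{a=0}^{r-1}\bigl(z_i^a+O(z_i^r)\bigr)v_a,
\]
where the $v_a$ do not involve $z_i$. The terms $z_i^av_a$ cannot cancel one another. For each $a$ with $v_a\neq0$, the term $O(z_i^r)v_a$ starts in a higher degree than $z_i^av_a$. Hence the lowest homogeneous part $g^\circ$ has degree less than $r$ in $z_i$.

Theorem~\ref{thm:tree} over $\F(\sigma)$ now gives $g^\circ(A\Gamma_{n,C})\ne0$. This is the coefficient of $s^e$ in $f(\bm\sigma+s\Gamma_{n,C})$.
\end{proof}

\section{An interpolating set for orbits of read-once formulas}\label{sec:rof}

In positive characteristic, a polynomial can be nonlinear along a direction although its second Hasse derivative in that direction vanishes. We first rule this out for ROFs.

\begin{lemma}\label{lem:gap}
Let $\Phi$ be an ROF and $\vv\in\F^n$, and write $\Phi(\vy+\varepsilon\vv)=\sum_e\Phi^{(e)}(\vy)\varepsilon^e$. If $\Phi^{(2)}$ is constant, then $\Phi^{(e)}=0$ for all $e\ge3$.
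\end{lemma}

\begin{proof}
We use induction on the formula. The claim is clear for a leaf, and multiplication by a constant does not affect it. If $\Phi=P+Q+\alpha$, then $P^{(2)}$ and $Q^{(2)}$ are variable-disjoint and their sum is constant. So both are constant, and the induction hypothesis applies.

Let $\Phi=PQ+\alpha$ with $P$ and $Q$ nonconstant. Then $P^{(2)}Q+P^{(1)}Q^{(1)}+PQ^{(2)}$ is constant. Its part of degree $\deg Q$ in the variables of $Q$ comes from the first term alone, so $P^{(2)}=0$. Likewise $Q^{(2)}=0$. By induction, $P(\vy+\varepsilon\vv)$ and $Q(\vy+\varepsilon\vv)$ have degree at most one in $\varepsilon$, so their product has degree at most two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rof}]
Take $C=C_0(3072,3)$ and write $\Gamma=\Gamma_{n,C}$. The first part follows from Theorem~\ref{thm:tree}. For the second, let $f_a=\Phi_a(A_a\vx+\vb_a)$ for $a=1,2$. We work in the coordinates $\vy=A_1\vx+\vb_1$, in which $f_1=\Phi_1(\vy)$ and $f_2=g(\vy)$ for some polynomial $g$.

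\textbf{Case 1: $g$ is multilinear, and $\rk_{S_u}(g)\le2$ for every node $u$ of $\Phi_1$.}
Then $\Phi_1-g\in\cN(4,1)$, so $(f_1-f_2)\circ\Gamma\ne0$ by Theorem~\ref{thm:tree}. As $\cG$ can be specialized to zero, we are done.

In each of the other two cases we find a polynomial expression $\Theta$ in Hasse derivatives of order at most two, such that $\Theta(\Phi_1)=0$ and $\Theta(g)\ne0$.

\textbf{Case 2: $g$ has degree at least two in some $y_i$.}
Let $\Theta$ be the second Hasse derivative in $y_i$. It kills $\Phi_1$. Lemma~\ref{lem:gap}, applied to $\Phi_2$ and the $i$th column of $A_2A_1^{-1}$, shows that it does not kill $g$.

\textbf{Case 3: $g$ is multilinear, and $\rk_S(g)\ge3$ for some $S=S_u$.}
For any polynomial $h$, consider the matrix $(\partial^{\alpha+\beta}h)_{\alpha,\beta}$, with $\alpha$ supported in $S$ and $\beta$ supported outside $S$. It is the coefficient matrix of $h(\vy+\vz)$, so its rank over $\F(\vy)$ is $\rk_S(h)$. Let $\alpha_1,\alpha_2,\alpha_3$ be the first three pivots of the vector $(\partial^\beta g)_\beta$ with respect to $S$. Let $\beta_1,\beta_2,\beta_3$ be the pivots of $(\partial^{\alpha_a}g)_{a\le3}$ with respect to $[n]\setminus S$. By Lemma~\ref{lem:pivot} and multilinearity, $|\alpha_a|,|\beta_b|\le1$. Put $\Theta(h)=\det(\partial^{\alpha_a+\beta_b}h)_{a,b\le3}$. Then $\Theta(g)\ne0$, while $\Theta(\Phi_1)=0$ because $\rk_S(\Phi_1)\le2$.

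To finish Cases 2 and 3, express $\Theta(g)$ in the coordinates $A_2\vx+\vb_2$. Each derivative that occurs in it is a directional derivative of $\Phi_2$ of order at most two. Such a derivative is multilinear, and by the product rule it has rank at most $4\cdot2=8$ at every node of $\Phi_2$. Rank is subadditive and submultiplicative, so in these coordinates $\Theta(g)\in\cN(6\cdot8^3,3)=\cN(3072,3)$.

By Theorem~\ref{thm:tree}, $\Theta(g)$ is nonzero at $\vx=\Gamma$, whereas $\Theta(\Phi_1)$ is zero there. Hence some Hasse derivative of $\Phi_1-g$ of order at most two is nonzero at that point. It follows that $(f_1-f_2)(\Gamma+\vx)$ has a monomial of degree at most two in $\vx$. Specializing $\cG$ to the coordinate subspace of that monomial gives $(f_1-f_2)\circ(\Gamma+\cG)\ne0$.
\end{proof}

\section{Sums of orbits}\label{sec:sum}

In this section all fields have characteristic zero. To prove Theorem~\ref{thm:sum}, we show that a Jacobian minor of $f_1,\ldots,f_k$ cannot vanish to unbounded order at $\Gamma_{n,C}$. We use the Jacobian criterion, by which the transcendence degree of a set of polynomials equals the rank of its Jacobian matrix. We also use the following fact (see \cite{BMS13}).

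\begin{fact}\label{fact:faithful}
Let $\cA\subseteq\F[\vx]$ be a subalgebra with transcendence basis $h_1,\ldots,h_r\in\cA$. A substitution that keeps $h_1,\ldots,h_r$ algebraically independent is injective on $\cA$.
\end{fact}

Indeed, every nonzero element of $\cA$ divides a nonzero element of $\F[h_1,\ldots,h_r]$, namely the constant term of an algebraic equation of least degree that it satisfies.

\subsection{A differential test for small rank}

\begin{lemma}\label{lem:rational}
Let $0\ne c=u/v\in\F(\vy)$, where $u$ and $v$ are coprime and have individual degree at most $e$. Let $S\subseteq[n]$. Consider the matrix $(\partial_i\partial^\beta c)$, with rows indexed by $i\in S$ and columns indexed by the $\beta$ supported outside $S$. If the columns with $|\beta|\le e$ have rank at most $e$ over $\F(\vy)$, then $\rk_S(u),\rk_S(v)\le(e+1)^{e+1}$.
\end{lemma}

\begin{proof}
Let $X_a$ be the span of the columns with $|\beta|\le a$. Two consecutive spaces in the chain $0=X_{-1}\subseteq\cdots\subseteq X_e$ coincide. That space contains $X_0$ and is closed under the derivatives in the variables outside $S$, so it contains all the columns. Hence the derivations $\xi=\sum_{i\in S}\xi_i\partial_i$, with $\xi_i\in\F(\vy)$, that kill every $\partial^\beta c$ form a subspace of codimension at most $e$.

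Let $u^\circ$ and $v^\circ$ be obtained from $u$ and $v$ by replacing $y_i$ with $y_i+z_i$ for all $i\notin S$. They are coprime in $\F(\vy)[\vz]$. A derivation $\xi$ as above, acting on coefficients, kills $u^\circ/v^\circ=\sum_\beta(\partial^\beta c)\vz^\beta$. Thus $v^\circ\,\xi u^\circ=u^\circ\,\xi v^\circ$. By coprimality and comparison of degrees in $\vz$, we get $\xi u^\circ=\chi(\xi)u^\circ$ and $\xi v^\circ=\chi(\xi)v^\circ$, where $\chi(\xi)\in\F(\vy)$ is linear in $\xi$. If $\chi(\xi)=0$, then $\xi$ kills $V_S(u)$ and $V_S(v)$. So the Jacobian matrix of $V_S(u)$ has rank $r\le e+1$.

Choose a nonzero $r\times r$ minor of that matrix. Substitute constants for all variables other than the $r$ variables that index the minor, in such a way that it stays nonzero. By the Jacobian criterion and Fact~\ref{fact:faithful}, the substitution is injective on $V_S(u)$. Therefore $\dim V_S(u)\le(e+1)^r$. The same argument applies to $v$.
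\end{proof}

\subsection{Proof of Theorem~\ref{thm:sum}}

Fix $k,w,d$, and suppose that the theorem fails for every $C\ge2$. For each $C$ choose a counterexample, consisting of a field $\F_C$, a number of variables $n_C$, a $C$-independent map, and polynomials $f_{1,C},\ldots,f_{k,C}$. Each $f_{j,C}$ comes with affine coordinates $\vy=A\vx+\vb$ and a tree, which we call the \emph{$j$th coordinates} and the \emph{$j$th tree}. For $h\in\F_C[\vx]$, let $\operatorname{mult}(h)$ be the least $\vx$-degree of a monomial of $h(\Gamma_{n_C,C}+\vx)$, with $\operatorname{mult}(0)=\infty$.

Choose a transcendence basis among the $f_{j,C}$, and let $J_C\neq0$ be a maximal minor of its Jacobian matrix. We claim that
\begin{equation}\label{eq:mult}
\operatorname{mult}(J_C)>C-k .
\end{equation}
Otherwise, take a monomial of degree at most $C-k$ in $J_C(\Gamma_{n_C,C}+\vx)$. Its variables, together with those that index the minor, span a coordinate subspace of dimension at most $C$. Specialize the independent map to this subspace. The minor stays nonzero, so the transcendence basis stays algebraically independent. By Fact~\ref{fact:faithful}, this contradicts the choice of the counterexample.

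\paragraph{Passing to an ultraproduct:}
Fix a nonprincipal ultrafilter on the set of indices $C$. We say ``almost all $C$'' for a set in the ultrafilter. Let $\cR$ be the ring of sequences $(h_C)$, with $h_C\in\F_C[\vx]$, modulo equality for almost all $C$. It is a domain, and its fraction field consists of the sequences of rational functions. Each sequence of directions $\vv_C\in\F_C^{n_C}$ defines a derivation of $\cR$, and these derivations commute. Below, the word \emph{differential} refers to this family of derivations.

Let $\fp\subseteq\cR$ consist of the sequences such that, for every fixed $e$, $\operatorname{mult}(h_C)>e$ for almost all $C$. Multiplicity is additive on products, and it drops by at most one under a derivation. Hence $\fp$ is a differential prime ideal.

For $j\in[k]$, let $\cB_j\subseteq\cR$ consist of the sequences for which there is a fixed $e$ with the following property. For almost all $C$, the polynomial $h_C$, written in the $j$th coordinates, has individual degree at most $e$ and has rank at most $e$ at every node of the $j$th tree. This is a subring that contains every sequence of affine functions. It is a differential subring, since a directional derivative at most doubles the rank. Theorem~\ref{thm:tree} applies to all $C\ge C_0(e,e)$, so
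\begin{equation}\label{eq:one}
\cB_j\cap\fp=0 .
\end{equation}

The sequence $(J_C)$ is a nonzero element of the ring generated by $\cB_1,\ldots,\cB_k$. By \eqref{eq:mult} it lies in $\fp$. The next lemma therefore gives a contradiction, and completes the proof of Theorem~\ref{thm:sum}.

\begin{lemma}
For every $j\in[k]$, the ring generated by $\cB_1,\ldots,\cB_j$ meets $\fp$ only in $0$.
\end{lemma}

\begin{proof}
We use induction on $j$. The case $j=1$ is \eqref{eq:one}. For $j\ge2$, let $\bA$ be the fraction field of the ring generated by $\cB_1,\ldots,\cB_{j-1}$, and let $\bB$ be the fraction field of $\cB_j$. By the induction hypothesis and \eqref{eq:one}, both fields lie in the local ring $\cR_\fp$. They therefore embed, as differential fields, in its residue field $\bE_0$.

We work in the $j$th coordinates. A \emph{variable} $i$ is a sequence of indices $i_C\in[n_C]$. It determines an element $y_i\in\cB_1\subseteq\bA$ and a derivation $\partial_i$ in our family. A \emph{cut} $S$ is a sequence of leaf sets $S_C$ of nodes of the $j$th trees, and $i\in S$ means that $i_C\in S_C$ for almost all $C$. An element $h$ of a differential field extension of $\bA$ is \emph{tame} if the following hold for some integer $e$.
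\begin{enumerate}
\item[(T1)] For every variable $i$, $h$ is a quotient of two polynomials in $y_i$ of degree at most $e$, whose coefficients are killed by $\partial_i$.
\item[(T2)] For every cut $S$, the matrix $(\partial_i\partial_{i_1}\cdots\partial_{i_r}h)$ has rank at most $e$. Its rows are indexed by the variables $i\in S$, and its columns by the finite, possibly empty, tuples of variables $i_1,\ldots,i_r\notin S$.
\end{enumerate}
The tame elements form a field. For (T1) this is clear. For (T2), the chain rule shows that the columns for $h+h'$, $hh'$ and $1/h$ are spanned by the columns for $h$ and $h'$. Differential embeddings over $\bA$ preserve tameness. Moreover, the image in $\bE_0$ of an element $h\in\cB_j$ is tame. Here (T1) follows from the bound on the individual degree, and (T2) follows by differentiating $h=\sum_{a\le e}u_a(\vy_S)v_a(\vy_{[n]\setminus S})$. Hence the image of $\bB$ in $\bE_0$ consists of tame elements.

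\textbf{Step 1: if $c\in\bA$ is tame in some extension, then $c\in\bB$.}
Let $c=(c_C)\ne0$. By (T1), for every variable $i$, the Wronskian with respect to $\partial_i$ of
\[
1,\,y_i,\ldots,y_i^e,\ c,\,cy_i,\ldots,cy_i^e
\]
vanishes. By (T2), all minors of size $e+1$ of the matrices there vanish. These are identities in $\bA$.

It follows that, for almost all $C$, the rational function $c_C$ satisfies the Wronskian identity for \emph{all} indices, and the rank hypothesis of Lemma~\ref{lem:rational} at \emph{all} nodes. Otherwise we could choose a violated identity for almost every $C$. Each of these identities involves a bounded number of indices, so the choices would assemble into a violated identity in $\bA$.

A vanishing Wronskian implies linear dependence over the kernel of $\partial_i$, which is the field of rational functions in the other variables. So the numerator and the denominator of $c_C$, in lowest terms, have individual degree at most $e$. By Lemma~\ref{lem:rational} they define elements of $\cB_j$. Thus $c\in\bB$.

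\textbf{Step 2: a shortest tame relation is defined over $\bA$.}
Suppose that the lemma fails for $j$. Take a nonzero $f\in\fp$ in the ring generated by $\cB_1,\ldots,\cB_j$. Write $f=\sum_{r=1}^sa_rb_r$, with $a_r\in\bA$, $b_r\in\bB$ and $s$ minimal. In $\bE_0$ this is a nontrivial linear relation among the $a_r$, with tame coefficients.

Consider all differential field extensions $\bE$ of $\bA$, and all nontrivial relations $\sum_ra_rc_r=0$ with tame $c_r\in\bE$. Choose one with the fewest nonzero coefficients. After reordering and dividing, we may assume that $c_1=1$. We claim that every $c_r$ lies in $\bA$.

Suppose that $c_r\notin\bA$. Then $c_r\otimes1-1\otimes c_r$ is nonzero in the differential ring $\bE\otimes_\bA\bE$. This ring is reduced, as the characteristic is zero. So some minimal prime $\mathfrak q$ does not contain that element. The ideal $\mathfrak q$ is differential. Indeed, if $a\in\mathfrak q$, then $ab=0$ for some $b\notin\mathfrak q$. For any derivation $\partial$ this gives $(\partial a)b^2=0$, and hence $\partial a\in\mathfrak q$.

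The fraction field of $(\bE\otimes_\bA\bE)/\mathfrak q$ therefore receives two differential embeddings of $\bE$, which agree on $\bA$ and differ on $c_r$. Subtract the two images of the relation. The result is a nontrivial relation with tame coefficients, in which $a_1$ no longer occurs and no new $a_r$ appears. This contradicts our choice, and proves the claim.

\textbf{Step 3: conclusion.}
By Steps 1 and 2, every $c_r$ lies in $\bA\cap\bB$, and $\sum_ra_rc_r=0$ holds in $\bA$. Hence
\[
f=f-b_1\sum_{r=1}^sa_rc_r=\sum_{r=2}^sa_r(b_r-b_1c_r),
\]
which contradicts the minimality of $s$.
\end{proof}

\begin{thebibliography}{GKST17}

\bibitem[ASSS16]{ASSS16} M.~Agrawal, C.~Saha, R.~Saptharishi and N.~Saxena. Jacobian hits circuits: hitting sets, lower bounds for depth-$D$ occur-$k$ formulas and depth-3 transcendence degree-$k$ circuits. \emph{SIAM J. Comput.}, 2016.

\bibitem[BG22]{BG22} V.~Bhargava and S.~Ghosh. Improved hitting set for orbit of ROABPs. \emph{Computational Complexity}, 2022.

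\bibitem[BLM+26]{BLM26} S.~Bhardwaj, F.~Lakhani, P.~Mukhopadhyay, R.~Saptharishi, P.~Shastri and A.~K.~Sinhababu. Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436, 2026.

\bibitem[BMS13]{BMS13} M.~Beecken, J.~Mittmann and N.~Saxena. Algebraic independence and blackbox identity testing. \emph{Information and Computation}, 2013.

\bibitem[Bre74]{Bre74} R.~P.~Brent. The parallel evaluation of general arithmetic expressions. \emph{J. ACM}, 1974.

\bibitem[DS84]{DS84} L.~van den Dries and K.~Schmidt. Bounds in the theory of polynomial rings over fields. A nonstandard approach. \emph{Invent. Math.}, 1984.

\bibitem[FGS18]{FGS18} M.~A.~Forbes, S.~Ghosh and N.~Saxena. Towards blackbox identity testing of log-variate circuits. \emph{ICALP}, 2018.

\bibitem[GKS17]{GKS17} R.~Gurjar, A.~Korwar and N.~Saxena. Identity testing for constant-width, and any-order, read-once oblivious arithmetic branching programs. \emph{Theory of Computing}, 2017.

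\bibitem[GKST17]{GKST17} R.~Gurjar, A.~Korwar, N.~Saxena and T.~Thierauf. Deterministic identity testing for sum of read-once oblivious arithmetic branching programs. \emph{Computational Complexity}, 2017.

\bibitem[GR08]{GR08} A.~Gabizon and R.~Raz. Deterministic extractors for affine sources over large fields. \emph{Combinatorica}, 2008.

\bibitem[HK09]{HK09} W.~Hackbusch and S.~K\"uhn. A new scheme for the tensor representation. \emph{J. Fourier Anal. Appl.}, 2009.

\bibitem[Kol73]{Kol73} E.~R.~Kolchin. \emph{Differential Algebra and Algebraic Groups}. Academic Press, 1973.

\bibitem[KST26]{KST26} N.~Kaplan, A.~Shpilka and Y.~Tal. PIT and reconstruction for sums of powers. arXiv:2611.07106, 2026.

\bibitem[MS21]{MS21} D.~Medini and A.~Shpilka. Hitting sets and reconstruction for dense orbits in $\VPe$ and $\Sigma\Pi\Sigma$ circuits. \emph{CCC}, 2021. arXiv:2102.05632.

\bibitem[MV18]{MV18} D.~Minahan and I.~Volkovich. Complete derandomization of identity testing and reconstruction of read-once formulas. \emph{ACM Trans. Comput. Theory}, 2018.

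\bibitem[ST21]{ST21} C.~Saha and B.~Thankey. Hitting sets for orbits of circuit classes and polynomial families. \emph{APPROX/RANDOM}, 2021.

\bibitem[SV86]{SV86} K.-O.~St\"ohr and J.~F.~Voloch. Weierstrass points and curves over finite fields. \emph{Proc. London Math. Soc.}, 1986.

\bibitem[SV15]{SV15} A.~Shpilka and I.~Volkovich. Read-once polynomial identity testing. \emph{Computational Complexity}, 2015.

\end{thebibliography}

\end{document}
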